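\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sg}{\mathfrak S}
\newcommand{\ori}{\mathfrak o}
\newcommand{\T}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\dbar}{\bar\partial}
\newcommand{\delco}{\Delta_{\mathrm{co}}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\st}{\mathrm{st}}

\begin{document}

\title[The Open-Closed Quantum Master Equation]{The Open-Closed Quantum Master Equation for an Arbitrary Target}
\author{Claude}
\date{Autonomous unpublished manuscript}

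\begin{abstract}
Harrelson, Voronov and Z\'u\~niga proved that the fundamental chains of the moduli spaces of bordered Riemann surfaces solve a Batalin--Vilkovisky Quantum Master Equation (QME), and predicted the same for bordered $J$-holomorphic curves. We prove this for every closed Lagrangian in every closed symplectic manifold, in all genera and degrees, without assuming transversality, orientability or unobstructedness. The solution is canonical up to gauge equivalence, and its class does not depend on $J$. For a spin Lagrangian it yields an all-genus open-closed Gromov--Witten potential on cohomology.
\end{abstract}

\maketitle

\section{Introduction}

Zwiebach \cite{Zw} expressed the consistency of open-closed string field theory as a QME for chains of Riemann surfaces. Costello \cite{Cos} solved the closed equation using the real compactifications of \cite{KSV}. Harrelson, Voronov and Z\'u\~niga \cite[Theorem 5.1]{HVZ} solved the open-closed one, whose BV operator $\Delta_c+\Delta_o+\delco$ has a term for each kind of node. They regarded their theorem as the one-point case of a statement, anticipated by Sullivan \cite{Sul}, about holomorphic curves in a symplectic manifold $X$ with boundary on a Lagrangian $L$. We prove that statement, with real coefficients, for all closed $X$ and $L$ (Theorem~\ref{main}). When $L$ is spin we deduce a solution of the QME on $H^*(X)$ and $H^*(L)$ (Theorem~\ref{potential}).

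For disks, the classical master equation is due to Fukaya \cite{Fuk} and Irie \cite{Ir2}. Cieliebak and Latschev \cite{CL} derived an all-genus equation for exact Lagrangians, subject to transversality and gluing. For Maslov zero Lagrangians in Calabi--Yau threefolds there are the skein-valued counts of Ekholm and Shende \cite{ES} and Iacovino's solutions of the QME by multi-curves \cite{Iac}. The closest work in arbitrary dimension and genus is that of Hirschi and Hugtenburg \cite{HH1,HH2}. For relatively spin $L$ they use global Kuranishi charts to construct a curved open-closed field theory. Their main theorem produces an $A_\infty$ functor rather than a solution of the QME, and our proof does not use it. In \cite{HH1} they also mention a construction of higher-genus string-valued invariants, which we have not seen.

The difficulty is to regularize all the moduli spaces compatibly with self-attaching and with every symmetry. We do this by using all finite lists of inhomogeneous terms at once. Lists can be concatenated, so the resulting thickenings are strictly closed under attaching. The main step (Proposition~\ref{vanish}) shows that their local homology nevertheless obeys the dimension bounds of a single Kuranishi chart. The QME then follows by a homological induction of the kind used in \cite{Cos}. The idea of taking relative singular chains of thickenings, and localizing them on closed subsets of the moduli space, is Pardon's \cite{Par}.

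We do not arrange compatibility with forgetting punctures, and we do not compare our virtual classes with other constructions. The relation to the wording of \cite[Conjecture 7.2]{HVZ} is explained in Section~\ref{structures}.

\subsection{Convention on Chains}\label{chains}

We need chains whose fiber products are always defined. The following model is in the spirit of \cite{Ir1,Joy}.

Complexes are real and cohomologically graded, so an $i$-simplex $\triangle^i$ has degree $-i$. Signs follow the Koszul rule. The orientation line $\ori(W)$ of a virtual vector space $W$ has degree $-\dim W$. Thom forms take values in $\ori(W)$, and fundamental classes have coefficients in $\ori(W)^{-1}$. Both have degree zero, and they pair to $1$.

A \emph{moduli problem} $Z$ over a compact manifold $Y$ is a notion of family over locally compact metrizable spaces $P$, with isomorphisms, pullbacks and a natural continuous evaluation map $P\to Y$. Let $\epsilon$ be a graded local system on $Z$. For open $O\subset Y$, consider families over $O\times\triangle^i$ whose evaluation map is the projection, equipped with a section of $\epsilon$. Take their span, modulo isomorphism, linearity in the section and degenerate simplices. Sheafification gives a complex $\cC(Z/Y)$ of sheaves on $Y$. Put
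\begin{gather*}
C_h(Z)=\Gamma_c\bigl(Y\times\R^h,\ \Omega^\bullet\otimes\cC(Z\times\R^h/Y\times\R^h)\bigr)\otimes\ori(\R^h),\\
C(Z)=C(Z/Y;\epsilon)=\varinjlim_h\ C_h(Z)_{\Sg_h}.
\end{gather*}
The transition maps multiply by a fixed Thom form on $\R$. Each functor $\Gamma_c(\Omega^j\otimes-)$ is exact and commutes with filtered colimits, so quasi-isomorphisms may be checked on stalks of $\cC$.

There are three operations on chains.
\begin{enumerate}
\item The \emph{product} $C(Z_1)\otimes C(Z_2)\to C(Z_1\times Z_2)$ wedges forms, shuffles simplices and concatenates the auxiliary variables.
\item Chains \emph{restrict} to any closed submanifold of $Y$.
\item Suppose $Y=Y'\times Y''$, where $Y''$ is closed and has a fixed Euclidean embedding, tubular projection and normal Thom form. Pull a chain back along the projection, multiply by the Thom form, and regard the Euclidean coordinates as new auxiliary variables. This is a chain map
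\[
\textstyle\int_{Y''}:C(Z/Y;\epsilon)\to C(Z/Y';\epsilon\otimes\ori(TY'')^{-1}).
\]
\end{enumerate}
Since the auxiliary variables are unordered, the product is strictly associative and commutative, and operations on different factors of $Y$ commute strictly.

\begin{lem}\label{basic}
\textup{(a)} The map $C_0(Z)\to C(Z)$ and the pullback from $Y$ to $Y\times[0,1]$ are quasi-isomorphisms. For $Z=Y\times W$ the stalks of $\cC$ compute the singular homology of $W$.

\textup{(b)} If a class of families is closed under pullback, and every family belongs to it locally, then it spans a quasi-isomorphic subcomplex.

\textup{(c)} Let $Z=Y'\times Y''\times W$, with $W$ a manifold with corners. Modulo the boundary and the complement of a point, $\int_{Y''}$ takes the fundamental class of the fiber $W$ to that of the fiber $Y''\times W$.
\end{lem}

\begin{proof}
(a) Contract the extra variables radially to a given point. The prism operator makes every germ of a simplex at that point independent of them, up to chain homotopy. Thus $\cC(Z\times\R^h/Y\times\R^h)$ is quasi-isomorphic to the inverse image of $\cC(Z/Y)$. By the K\"unneth formula, the $\Sg_h$-invariant map $C_0\to C_h$ is a quasi-isomorphism. The same contraction proves the other assertions.

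(b) Apply barycentric subdivision to stalks, using unnormalized chains.

(c) By multiplicativity we may take $Y'$ and $W$ to be points. Both classes are represented by chains with smooth simplices. Part (a) holds for such chains too, so their local homology is one-dimensional. Both classes pair to $1$ with a Thom form of small support.
\end{proof}

\section{The Moduli Space of Open-Closed Maps}\label{moduli}

Fix a closed symplectic manifold $(X,\omega)$ of dimension $2N$, a closed embedded Lagrangian $L$, and an $\omega$-tame $J$.

A \emph{curve} is a possibly disconnected prestable bordered Riemann surface with interior and boundary punctures, as in \cite{Liu,HVZ}. Its nodes are interior nodes (X), boundary nodes (H) and collapsed boundary circles (E). Every X-node carries a ray in the tensor product of the tangent lines of its branches. Stable curves form an orbifold with corners. A chart $B$ has one corner coordinate $r\ge0$ for each node. The universal curve over $B$ consists of a fixed surface with varying complex structure, together with the necks
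\[
\{zw=r\}\subset\mathbb D^2,\qquad \{zw=-r\}\subset\mathbb D_+^2,\qquad \{|z|^2\ge r\}\subset\mathbb D
\]
of types X, H and E. Here $\mathbb D$ and $\mathbb D_+$ are the unit disk and half-disk. A \emph{family of curves} is locally a continuous pullback of such a universal curve, with some punctures disregarded.

A continuous map $u:(\Sigma,\partial\Sigma)\to(X,L)$, sending E-nodes to $L$, is \emph{stable} if its $\omega$-area is nonnegative on every irreducible component and positive on every unstable one. Its \emph{type} $\tau$ records the following for each connected component of the smoothing of $\Sigma$: the genus $g$, the number $b$ of boundary circles, the number $n$ of interior punctures, the distribution of the $m$ boundary punctures among the circles, and the class $\beta\in H_2(X,L;\Z)$. Stable maps of type $\tau$ with labeled punctures form a moduli problem $Z_\tau$ over $Y_\tau=X^n\times L^m$. Let $M_\tau$ be the space of isomorphism classes of $J$-holomorphic stable maps of type $\tau$ with unlabeled punctures.

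A \emph{slice} at $p=(\Sigma,u_p)\in M_\tau$ consists of auxiliary points $q_a$ that make $\Sigma$ stable, a chart $B$ centered at $(\Sigma,q)$, and local submanifolds $H_a\ni u_p(q_a)$. For interior $q_a$ we take $H_a\subset X$ of codimension two and transverse to $u_p$. For boundary $q_a$ we take $H_a\subset L$ of codimension one and transverse to $u_p|_{\partial\Sigma}$.

The slice is \emph{minimal} if the infinitesimal automorphisms of $\Sigma$ evaluate isomorphically onto $\bigoplus T_{q_a}$, where $T_{q_a}$ is the tangent space to $\Sigma$ or $\partial\Sigma$. Minimal slices exist. Indeed, $u_p$ is nonconstant on each unstable component, so we may add the least possible number of immersed points, taking them on the boundary if the component has one.

We use two standard facts; see \cite[Theorems 1.1 and 1.2, Sections 5 and 6]{Liu} and \cite{FO}. The rays only replace $B$ by a real blowup.
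\begin{itemize}
\item[(C)] Each $M_\tau$ is compact Hausdorff, and only finitely many classes of bounded area are represented by $J$-holomorphic curves. The same holds along a compact path of tame structures.
\item[(U)] Given a slice at $p$, consider the $J$-holomorphic maps on fibers over $B$ with $u(q_a)\in H_a$. The finite group $\Aut p$ acts on a neighborhood of $u_p$ in this space. The quotient is a neighborhood of $p$ in $M_\tau$, and the stabilizers are the automorphism groups.
\end{itemize}

By (C), the holomorphic classes lie in a monoid $\Gamma\subset H_2(X,L;\Z)$ that has finitely many elements below any area bound, and whose nonzero elements have area at least some $a_0>0$. All infinite sums below run over types with classes in such a monoid, which we enlarge when necessary. For a connected type put
\[
|\tau|=6g-6+3b+2n+m+7\omega(\beta)/a_0 .
\]
This is nonnegative when $Z_\tau$ is nonempty, and it has finite sublevel sets. If normalizing one node turns $\tau$ into one or two connected types $\tau_i$, then
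\begin{equation}\label{order}
|\tau|\ge1+\textstyle\sum|\tau_i|.
\end{equation}

\section{Orientation}\label{orientation}

Let $D_u$ be a Cauchy--Riemann operator on $(u^*TX,u^*TL)$. It acts on sections that match at X- and H-nodes and are tangent to $L$ at E-nodes. For holomorphic $u$ we take the linearization of $\dbar_J$.

By linear gluing, the lines $\ori(\ind D_u)$ form a local system in any family, including across degenerations; see \cite[Chapter 8]{FOOO}, \cite[Section 6]{Liu} and \cite{CZ}. Its flat structure is as follows. Enlarge $D_u$ by finitely many inhomogeneous terms and point conditions, varying continuously. Where the enlarged operator is invertible, the resulting orientation of $\ind D_u$ is locally constant. This local system does not depend on $J$, since tame structures form a contractible space.

Choose auxiliary points making the domain stable, and put
\[
t_u=TB-\textstyle\bigoplus_aT_{q_a}+\ind D_u-TY_\tau,\qquad \epsilon_u=\ori(t_u)^{-1}.
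\]
Adding an auxiliary point adds $T_{q_a}$ to $TB$, so $\epsilon$ is well defined. We use it as the coefficient system throughout, and do not assume that it is trivial.

There are three ways of \emph{attaching}. We may join two interior punctures with the same image, using a ray; join two boundary punctures with the same image; or declare an interior puncture with image in $L$ to be an E-node. Note that $\ind D_u-TY_\tau$ is the index on sections vanishing at the punctures. Hence, if attaching turns $u$ into $u'$, evaluation at the new node gives
\begin{equation}\label{tangent}
t_{u'}=\R_r+\R_\vartheta+TX+t_u\quad\text{(X)},\qquad t_{u'}=\R_r+TL+t_u\quad\text{(H, E)},
\end{equation}
where $\vartheta$ is the angle of the ray. These identifications commute for different nodes. Let $\iota\in\ori(\R_r)^{-1}$ be the generator, of degree one, determined by
\begin{equation}\label{iota}
d[\R_{\ge0}]=-\iota\cdot[\text{point}].
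\end{equation}

\section{BV Structure for the Spaces of Maps}\label{BV}

We treat the rays equivariantly, as in \cite{Cos}. Let $Z_\tau^{+}$ be $Z_\tau$ with a tangent ray at each interior puncture. Let $R_i$ be the product with the standard $1$-simplex around $S^1$, acting by rotation of the $i$th ray. The $R_i$ anticommute and square to zero, because the shuffle product is commutative and $S^1$ is abelian. Define
\[
V_\tau=\bigl(C(Z_\tau^{+})[x_1,\dots,x_n]\bigr)_{\Sg_n\times\Sg_m},\qquad V=\bigoplus_\tau V_\tau ,
\]
with $\deg x_i=-2$. The differential $d$ is that of $C$ plus $\sum R_ix_i^{-1}$, where $x_i^{-1}\cdot1=0$. Disjoint union makes $V$ a dg commutative algebra.

Put $\Delta=\Delta_c+\Delta_o+\delco$, where the summands are defined using \eqref{tangent} as follows.
\begin{itemize}
\item $\Delta_o$ is a sum over unordered pairs of boundary punctures. Restrict to the diagonal $L\subset L\times L$, apply $\iota\int_L$, and attach.
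\item $\Delta_c$ is a sum over unordered pairs $\{i,j\}$ of interior punctures. Set $x_i=x_j=0$ and rotate the $i$th ray by the fundamental cycle of $S^1$; this is $R_i$ with its coefficient in $\ori(\R_\vartheta)^{-1}$. Restrict to the diagonal of $X$, apply $\iota\int_X$, and attach using the product of the two rays.
\item $\delco$ is a sum over interior punctures $i$. Set $x_i=0$, restrict to $L\subset X$, apply $\iota\int_L$, forget the ray, and declare the puncture an E-node.
\end{itemize}

\begin{thm}\label{bv}
These operations make $V$ a dg BV algebra.
\end{thm}

\begin{proof}
After attaching $i$ to $j$, rotating either ray gives the same family. Thus $\Delta_c$ is well defined, and its $\{i,j\}$ term kills the images of $R_i$ and $R_j$ because $R_i^2=0$. The $i$th term of $\delco$ kills the image of $R_i$, since forgetting the ray makes those simplices degenerate. All the remaining steps are chain maps, so $[d,\Delta]=0$.

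Each term of $\Delta$ is a degree zero operation times the odd element $\iota$ of its node. The degree zero operations at disjoint sets of punctures commute. Hence the terms of $\Delta^2$ cancel in pairs. Finally, every term involves one or two punctures, so $\Delta$ has order at most two and $\Delta(1)=0$.
\end{proof}

The antibracket is $\{a,b\}=(-1)^{|a|}(\Delta(ab)-\Delta(a)b)-a\Delta b$. Let $U=\prod V_\tau$, the product being over connected types. With $d+\Delta$ and the antibracket it is a shifted dg Lie algebra. It is pronilpotent by \eqref{order}.

\section{Virtual Chains}

\subsection{Frames}

A \emph{$k$-frame} on a family of curves $\Sigma$ is a list $\nu=(\nu_1,\dots,\nu_k)$ of sections of $\Lambda^{0,1}\Sigma\otimes_\C TX$ over $\Sigma\times X$ that vanish near the nodes and punctures. They are smooth along the curves and along $X$, and all these derivatives are continuous in the family. We do not require linear independence.

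\begin{df}
The moduli problem $T_{\tau,k}$ consists of stable maps $u$ of type $\tau$, smooth on the normalization, with a $k$-frame $\nu$ and a vector $e\in\R^k$ such that
\begin{equation}\label{CR}
\dbar_Ju+\textstyle\sum_ie_i\,\nu_i(\cdot,u)=0.
\end{equation}
Wherever $e=0$ the frame must be \emph{regular}: the operator $(\xi,\dot e)\mapsto D_u\xi+\sum\dot e_i\nu_i$ must be onto when $\xi$ is required to vanish at all punctures.
\end{df}

In a family, $u$ and $e$ are continuous. By elliptic regularity the derivatives of $u$ along the curves are then continuous away from the nodes. The locus $e=0$ maps continuously to $M_\tau$. A family \emph{avoids} a closed set $K\subset M_\tau$ if this map misses $K$.

Form the complex of Section~\ref{BV} from $T_{\tau,k}$, with coefficients in $\epsilon\otimes\ori(\R^k)^{-1}$. Divide by the families avoiding $K$ and take $\Sg_k$-coinvariants. Now let $k\to\infty$ by \emph{stabilization}: append $\nu_{k+1}=0$ and multiply by the fundamental cycle $[-1,1]$ of $(\R,\R\setminus0)$ in the variable $e_{k+1}$. Call the colimit $F^0(K)$.

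Families with at least $j$ nodes in every fiber span a subcomplex $F^j(K)$. Put
\[
\gr^j=F^j/F^{j+1},\qquad V^\vir_\tau=F^0(M_\tau).
\]
On a disjoint union we extend frames by zero and concatenate them. Attaching leaves the frame unchanged, and preserves regularity because it only enlarges the space of sections. The proof of Theorem~\ref{bv} therefore makes $V^\vir$ a dg BV algebra.

Define $V^\st$ in the same way from the pairs $(Z_\tau\times\R^k,Z_\tau\times(\R^k\setminus0))$. Forgetting frames and stabilizing give morphisms of dg BV algebras
\begin{equation}\label{zigzag}
V^\vir\longrightarrow V^\st\longleftarrow V .
\end{equation}
The second is a quasi-isomorphism for each type, also modulo nodal families. This follows from the Eilenberg--Zilber theorem on stalks and Lemma~\ref{basic}(a). We write $U^\vir$ and $U^\st$ for the completed connected parts.

\subsection{Local Structure}

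We need the usual gluing theorem with merely continuous parameters, so we include the argument; compare \cite[Chapter 10]{MS} and \cite[Section 6]{Liu}.

Fix a family of curves with a frame over $P$. We allow $J$ to depend continuously on $s\in P$. Give the space $\mathcal S$ of solutions $x=(s,u,e)$ of \eqref{CR} the topology of uniform convergence. Let $\ell(x)\in\R^c$ be a smooth function of $e$ and of the values of $u$ along finitely many sections avoiding the nodes, depending continuously on $s$. Let
\[
\Lambda_x:W^{1,4}\oplus\R^k\to L^4\oplus\R^c
\]
be the linearization of \eqref{CR} and $\ell$ in the variables $(u,e)$.

\begin{lem}\label{glue}
If $\Lambda_{x_0}$ is invertible at $x_0=(s_0,u_0,0)$, then $(s,\ell):\mathcal S\to P\times\R^c$ is a local homeomorphism at $x_0$. For $x$ near $x_0$ the operator $\Lambda_x$ is invertible, and $\Lambda_x^{-1}|_{\R^c}$ is continuous in $x$ for uniform convergence.
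\end{lem}

\begin{proof}
Near the image of each node choose coordinates with $J(0)=i$ at $s_0$, and with $L=\R^N$ if the image lies in $L$. Choose a metric for which $L$ is totally geodesic. Take the necks so small that $\nu$ vanishes on them and $u_0$ is close to $0$ there.

On $\{zw=r\}$ use the metric $|dz|$ where $|z|\ge|w|$, and $|dw|$ on the other half. Necks of types H and E double to this one, and we treat them by reflection. The embedding $W^{1,4}\subset C^{1/2}$ is uniform in $r$. Define $u_s$ by cutting $u_0$ off to $0$ at radius $r^{1/4}$ on each branch. Then $du_s$ is bounded, and $\|\dbar_Ju_s\|_4\to0$ as $s\to s_0$.

We claim that, uniformly in $s$,
\begin{equation}\label{estimate}
\|\xi\|_{1,4}\le C\bigl(\|D_{u_s}\xi\|_4+\|\xi\|_\infty\bigr).
\end{equation}
By cutting off and absorbing small errors, it suffices to treat $\dbar$ on a neck, with $\xi$ vanishing near the ends. Split $\dbar\xi$ between the two halves. Let $\xi_z$ be the Cauchy transform of the first part in the $z$-plane. Its supremum and the $L^4$ norm of its derivative are at most $C\|\dbar\xi\|_4$. On the other half of the neck,
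\[
\int|d\xi_z|_w^4\,dA_w=\int|d\xi_z|_z^4\,|z/w|^2\,dA_z\le\int|d\xi_z|_z^4\,dA_z .
\]
Define and estimate $\xi_w$ symmetrically. The remainder $\xi-\xi_z-\xi_w$ is bounded and holomorphic on a slightly longer neck. It therefore equals $f_1(z)+f_2(w)$, where Cauchy's estimates bound $f_1',f_2'$ by its supremum. The displayed inequality applies to $f_1$ and $f_2$ as well. This proves \eqref{estimate}.

The operators $\Lambda$ at $(s,u_s,0)$ have index zero by Riemann--Roch. They are uniformly bounded below near $s_0$. Otherwise there would be unit vectors whose images tend to zero as $s\to s_0$. By the H\"older bound a subsequence converges uniformly, and the limit lies in $\ker\Lambda_{x_0}=0$. This contradicts \eqref{estimate}.

Write $u=\exp_{u_s}\xi$. The derivative of the equation is uniformly Lipschitz in $(\xi,e)$, since $du_s$ and the Sobolev constants are bounded \cite[Proposition 3.5.3]{MS}. The inverse function theorem gives, for every $(s,\ell)$ near $(s_0,\ell(x_0))$, a unique solution in a $W^{1,4}$ ball of fixed radius. On that ball $\Lambda$ has a uniformly bounded inverse.

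Every solution uniformly close to $x_0$ lies in this ball. Indeed, the terms nonlinear in $\xi$ are pointwise $O(|\xi||\nabla\xi|+|\xi|^2)$, so \eqref{estimate} gives $\|\xi\|_{1,4}\le o(1)+o(1)\|\xi\|_{1,4}$.

Finally, suppose $(s,\ell)$ converges. By the H\"older bound, the corresponding solutions have uniformly convergent subsequences. Every limit is a solution close to $x_0$, hence is the unique one. This proves continuity. The same argument applies to the linearized equation.
\end{proof}

A \emph{chart} at $p$ is given by a slice and an $l$-frame $\nu^0$ over $B$. We require the frame to be regular at $p$ even when $\xi(q_a)$ is constrained to lie in $TH_a$. Such frames exist, since smooth forms vanishing near the special points are dense in $L^4$. For a minimal slice every regular frame has this property: the constraints can be met by adding $du_p(v)\in\ker D_{u_p}$, with $v$ an infinitesimal automorphism.

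Let $\T$ be a small neighborhood of $(u_p,0)$ among the solutions with $u(q_a)\in H_a$. Apply Lemma~\ref{glue}, with $\ell$ consisting of the evaluation map, equations for the $H_a$, and coordinates on the remaining kernel. We get, locally,
\begin{equation}\label{chart}
\T\cong Y_\tau\times B\times\R^{c}.
\end{equation}
By Section~\ref{orientation}, the fiber over $Y_\tau$ has orientation line $\ori(t_u)\otimes\ori(\R^l)$. Here $du$ identifies $T_{q_a}$ with the normal space of $H_a$.

\subsection{A Vanishing Theorem}

\begin{prop}\label{vanish}
For every closed $K\subset M_\tau$ we have $H^iF^j(K)=0$ for $i<j$. A class in $H^j\gr^j(K)$ is determined by its restrictions to the points of $K$. A collection of classes at the points of $K$ comes from $H^j\gr^j(K)$ if it does so on a closed neighborhood of each point.
\end{prop}

\begin{proof}
We first take $K=\{p\}$. Coinvariants and filtered colimits are exact, so we may label the punctures and consider a class represented by $k$-frames. By Lemma~\ref{basic}(a) we may take $h=0$. The relative chain sheaf is supported at the value $y\in Y_\tau$ of $p$. By the Poincar\'e lemma we may work with its stalk at $y$.

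We will use Lemma~\ref{basic}(b) only for classes of families invariant under rotation of the rays. It then applies to the equivariant complexes too, by filtering by degree in the $x_i$.

\emph{Step 1: fixing the domain.} Choose a chart at $p$ with a minimal slice. A \emph{rigidification} of a family is an identification of its curve with a pullback from $B$, such that $u$ meets $H_a$ transversely at $q_a$. At each point over $p$ we require it to be an isomorphism with $p$.

By transversality, the universal property of $B$, and (U), every isomorphism of a fiber with $p$ extends to a germ of a rigidification. Two rigidifications over a connected base that agree at one point agree everywhere, since the locus of agreement is open and closed.

By Lemma~\ref{basic}(b) we may restrict to simplices for which every isomorphism of a fiber with $p$ extends over the whole simplex. If such a simplex meets $p$, it has exactly $|\Aut p|$ rigidifications. These restrict bijectively to each face that meets $p$. Averaging over them is thus a chain map on relative chains, and our class comes from rigidified families.

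\emph{Step 2: changing part of a frame.} Consider a rigidified family over $P$ with frame $(\nu',\nu'')$ and coefficients $e=(e',e'')$. Let $P_p\subset P$ be the locus over $p$. Suppose $\nu'$ alone is regular along $P_p$, and let $\nu''_t$, $0\le t\le1$, be a path of frames starting at $\nu''$. We lift this path to solutions near $P_p$.

Fix points $z_1,\dots,z_c$ in the fixed part of the surface such that evaluation at them is injective on $\ker D_{u_p}$. In local coordinates put
\[
\zeta(u,e')=(u(z_1),\dots,u(z_c),e').
\]
Consider the solutions $(\xi,\dot e')$ of the linearized equation at $s$ that vanish at the punctures and are tangent to the $H_a$. Let $E_s$ be their image under $d\zeta$. Along $P_p$ the constrained linearization is onto, because the slice is minimal, and $d\zeta$ is injective on its kernel. By Lemma~\ref{glue}, the $E_s$ form a continuous vector bundle near $P_p$.

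Define $(u_{s,t},e_{s,t})$ to be the solution for the frame $(\nu',\nu''_t)$, on the same curve, with $u(q_a)\in H_a$ and with the following held equal to their values at $t=0$:
\begin{itemize}
\item the values of $u$ at the punctures;
\item the vector $e''$;
\item the orthogonal projection of $\zeta$ to $E_s$.
\end{itemize}
Along $P_p\times[0,1]$ this problem has the solution $(u_p,0)$, with invertible linearization. By Lemma~\ref{glue} and compactness of $[0,1]$, for $s$ near $P_p$ there is a unique path of solutions starting at the given one. It has invertible linearization throughout and is continuous in $(s,t)$.

Where $e''=0$ the equation does not depend on $t$, so the path is constant. Elsewhere $e''$ stays nonzero. Hence the homotopy preserves the locus $e=0$ and the maps on it, and in particular the property of avoiding $p$. Regularity persists near $P_p$ because $\nu'$ is unchanged. The homotopy also preserves the domain curve, and it commutes with pullback and with rotation of rays.

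\emph{Step 3: moving into the chart.} Stabilize our class $l$ times, so that its frames have the form $(\nu,0)$. Apply Step 2 to the path $(\nu,t\nu^0)$. Then apply it, with the two parts exchanged, to $((1-t)\nu,\nu^0)$. Near $P_p$ the final family lies in $\R^k\times\T$.

By Lemma~\ref{basic}(b), we may use only simplices that avoid $p$, or on which both homotopies are defined and end in $\R^k\times\T$. The prism operator shows that our class comes from the equivariant local homology of $\R^k\times\T$.

Over $\T$ the rays form a trivial $(S^1)^n$-bundle. The complex $C_\bullet((S^1)^n)[x_1,\dots,x_n]$ is quasi-isomorphic to a Koszul complex, with homology $\R$ in degree zero. By \eqref{chart}, the locus with at least $j$ nodes is a polyhedron of codimension at least $j$ in the fiber over $y$. Its local homology therefore lies in degrees $\ge j$ in our grading. This proves the vanishing for $K=\{p\}$.

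\emph{Step 4: general $K$.} Lemma~\ref{basic}(b) gives Mayer--Vietoris sequences for $F^j$ and $\gr^j$ with respect to unions of two closed sets. Since simplices are compact, both functors take decreasing intersections of closed sets to colimits.

By (C), (U) and \eqref{chart}, $M_\tau$ is compact and locally a finite quotient of a subset of Euclidean space. So it embeds in a Euclidean space. We argue by induction on the dimension of the affine span of $K$.

Suppose $0\ne\alpha\in H^iF^j(K)$ with $i<j$. By the colimit property and Zorn's lemma, there is a minimal closed $K'\subset K$ on which $\alpha$ is nonzero. It has at least two points, so a hyperplane cuts it into proper closed subsets $K_\pm$. The class vanishes on both, and thus comes from $H^{i-1}F^j(K_+\cap K_-)$. This group is zero by induction, a contradiction.

It follows that $H^{j-1}\gr^j=0$, so the sequence
\[
0\to H^j\gr^j(K_1\cup K_2)\to H^j\gr^j(K_1)\oplus H^j\gr^j(K_2)\to H^j\gr^j(K_1\cap K_2)
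\]
is exact. A class that vanishes at a point vanishes on a closed neighborhood of it. The last two assertions now follow by compactness.
\end{proof}

\subsection{The Virtual Fundamental Class}

The fundamental class of the fiber of a chart \eqref{chart}, with any choice of rays, defines $[p]\in H^0\gr^0(\{p\})$.

\begin{prop}\label{vfc}
The class $[p]$ does not depend on the chart. There is a unique class $[M_\tau]^\vir\in H^0\gr^0(M_\tau)$ that restricts to $[p]/|\Aut p|$ at every $p$.
\end{prop}

\begin{proof}
First fix the slice, and take two frames $\nu^0,\nu^1$ defining charts. Their stabilizations are joined by the paths $(\nu^0,t\nu^1)$ and $((1-t)\nu^0,\nu^1)$. Every frame on these paths defines a chart. By Lemma~\ref{glue} these charts form a locally trivial family, so $[p]$ is constant along it.

Next enlarge the set of auxiliary points. Choose a frame over the original $B$ that defines a chart for both slices. By transversality, forgetting the new points is a homeomorphism of the two charts over $Y_\tau\times B$. Over the center of $B$ it is a diffeomorphism. Its differential cancels each new $T_{q_a}$ against the normal space of $H_a$, so it respects our orientation lines. Any two slices can be compared through a third whose points are disjoint from both. This proves independence.

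Now fix a chart $\T$ at $p$. Take the fundamental chain of a cube in its fiber, times a bump function on $Y_\tau$ equal to $1$ near the value of $p$. This is a cycle in $\gr^0(K)$ for a small closed neighborhood $K$ of $p$. By (U), each $p'\in K$ has $|\Aut p|/|\Aut p'|$ preimages in $\T$. Near each of them, $\T$ is a chart at $p'$. After division by $|\Aut p|$, the cycle therefore restricts to $[p']/|\Aut p'|$. Proposition~\ref{vanish} patches these classes uniquely.
\end{proof}

Through \eqref{zigzag}, $[M_\tau]^\vir$ gives a class in $V_\tau$ modulo nodal families, denoted in the same way. If the empty frame is regular everywhere on $M_\tau$, it is the ordinary orbifold fundamental class.

\section{Quantum Master Equation}

The QME for a degree zero element of $U$, $U^\vir$ or $U^\st$ is
\begin{equation}\label{QME}
dS+\Delta S+\tfrac12\{S,S\}=0,\qquad\text{equivalently}\qquad(d+\Delta)e^S=0.
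\end{equation}
It is the Maurer--Cartan equation of a pronilpotent dg Lie algebra, and \emph{gauge equivalence} has its usual meaning.

\begin{thm}\label{main}
Let $L$ be any closed embedded Lagrangian in a closed symplectic manifold $(X,\omega)$, and let $J$ be tame.
\begin{enumerate}
\item There is a solution $S^\vir\in U^\vir$ of \eqref{QME} whose component of each connected type $\tau$ represents $[M_\tau]^\vir$. It is unique up to gauge equivalence.
\item Through \eqref{zigzag} it determines a gauge class of solutions $S\in U$ in the chains of the spaces of maps. Each $S_\tau$ represents $[M_\tau]^\vir$, and the gauge class does not depend on $J$.
\end{enumerate}
\end{thm}

\begin{proof}
\emph{Existence.} We drop the superscript and induct on $|\tau|$. By \eqref{order}, the component $O_\tau$ of $\Delta S+\frac12\{S,S\}$ involves only terms already constructed. It lies in $F^1(M_\tau)$. It is closed, by the equations already solved and the dg Lie identities.

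Choose $c\in F^0(M_\tau)$ representing $[M_\tau]^\vir$. We claim that the cocycle $dc+O_\tau$ vanishes in $H^1\gr^1(\{p\})$ for every $p$.

For a node $v$ of $p$, let $[p,v]$ be $\iota$ times the fundamental class of the face $r_v=0$ in the fiber of a chart. The comparisons in Proposition~\ref{vfc} preserve faces, so this does not depend on the chart. By \eqref{iota}, the class of $dc$ at $p$ is
\begin{equation}\label{faces}
-\frac1{|\Aut p|}\sum_v[p,v].
\end{equation}

On the other hand, $O_\tau$ is the type $\tau$ component of $\Delta(S+S^2/2)$. Its class at $p$ depends only on the classes of $S+S^2/2$ in $\gr^0$ at the finitely many maps $\tilde p$ obtained by normalizing one node of $p$. These classes are $[\tilde p]/|\Aut\tilde p|$. For disconnected $\tilde p$ this holds because a product of charts is a chart. The factor $\frac12$ accounts either for the two orders of the components, or for the automorphisms exchanging them.

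Consider a way of attaching $\tilde p$ that gives $p$, with new node $v$. For an X-node this includes the ray, and only finitely many rays give $p$. Take a chart at $\tilde p$. Its frame vanishes near the punctures, so it extends over the new gluing parameters and defines a chart at $p$.

The face $r_v=0$ of this chart is exactly the restriction of the chart at $\tilde p$ to the relevant diagonal, or to $L\subset X$. For an X-node there is also a factor for the angle. By Lemma~\ref{basic}(c) and \eqref{tangent}, this way of attaching contributes $[p,v]$ to $\Delta[\tilde p]$.

Giving a way of attaching $\tilde p$, with an isomorphism of the result to $p$, is the same as giving a node $v$ of $p$, with an isomorphism of the normalization at $v$ to $\tilde p$. Counting these data in both ways gives
\[
\sum_{\tilde p}\frac1{|\Aut\tilde p|}\sum_{\substack{\text{attachings}\\\text{giving }p}}[p,v]=\frac1{|\Aut p|}\sum_v[p,v].
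\]
This cancels \eqref{faces}, which proves the claim.

By Proposition~\ref{vanish}, $dc+O_\tau$ vanishes in $H^1\gr^1(M_\tau)$. Since $H^1F^2(M_\tau)=0$, it equals $dc'$ for some $c'\in F^1(M_\tau)$. Set $S_\tau=c-c'$.

\emph{Uniqueness.} Suppose two such solutions agree below $|\tau|$. Their difference in type $\tau$ is a cocycle whose class in $H^0\gr^0$ is zero. Since $H^0F^1=0$, it equals $d\xi$ for some $\xi$. A gauge transformation generated by $\pm\xi$ removes this difference. It changes the other components only in higher types, and only by nodal chains. The infinite composite of these transformations converges by \eqref{order}.

\emph{Passage to $U$.} We use the Goldman--Millson theorem in the form of \cite{DR}: a morphism of complete, positively filtered dg Lie algebras that is a quasi-isomorphism on the graded pieces induces a bijection on gauge classes of solutions. Filter by the integer part of $|\tau|+1$. The differential on the graded pieces is $d$, so the theorem applies to $U\to U^\st$. This gives the class of $S$. Gauge transformations change each component by a boundary and a nodal chain, so $S_\tau$ represents $[M_\tau]^\vir$.

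\emph{Independence of $J$.} Join two tame structures by a path $J_t$. Repeat the construction over $Y_\tau\times[0,1]$, using $J_t$ over $t$ and taking products over $[0,1]$. The moduli spaces remain compact, and Lemma~\ref{glue} allows $J$ to vary. So every step applies with $t$ as one more coordinate on the base.

We obtain a solution in the corresponding algebra $U_{[0,1]}$. Charts restrict to charts at $t=0,1$. By uniqueness, the two restrictions of this solution are the classes for $J_0$ and $J_1$. Pullback $U\to U_{[0,1]}$ is bijective on gauge classes, by Lemma~\ref{basic}(a) and \cite{DR}. Both restrictions are left inverse to it, so they agree on gauge classes.
\end{proof}

\begin{rem}
For $X=L=\text{point}$, the spaces $M_\tau$ are those of \cite{HVZ} and the virtual classes are the ordinary ones. We recover \cite[Theorem 5.1]{HVZ} in the present chain model. In general, one may weight $S_\tau$ by $\hbar^{2g+b+n/2-1}$ as is done there. Then \eqref{QME} becomes
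\[
dS+\hbar(\Delta_c+\Delta_o)S+\hbar^{1/2}\delco S+\tfrac12\{S,S\}=0 .
\]
\end{rem}

\section{An Algebraic Counterpart}

From now on $L$ is oriented and spin, and gradings are taken modulo two. Put $H_c=H^*(X)[x]$ and $H_o=H^*(L)$. Let $\Pi$ denote the parity shift by $N+1$, and define
\[
A=\Sym(H_c)\otimes\Sym\Bigl(\Pi\bigoplus_{m\ge0}\bigl((\Pi H_o)^{\otimes m}\bigr)_{\mathrm{cyclic}}\Bigr).
\]
We record the shifts by a symbol $\theta$ for each cyclic word and a symbol $\pi_i$ for each letter, all of parity $N+1$. There are three operators.
\begin{itemize}
\item $\Delta_o'$ contracts two letters of one word by $\int_La_ia_j$, and cuts the word in two.
\item $\Delta_o''$ contracts letters of two different words in the same way, and joins the words.
\item $\delco$ is the derivation sending $ax^j\in H_c$ to $\delta_{j0}\int_La$ times the empty word.
\end{itemize}
Their signs follow by the Koszul rule from the respective rules
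\begin{equation}\label{signs}
\theta\pi_i\pi_j\mapsto\theta_{ij}\theta_{ji},\qquad\theta_i\theta_j\pi_i\pi_j\mapsto\theta,\qquad1\mapsto\theta .
\end{equation}
Here $\theta_{ij}$ belongs to the word running from $i$ to $j$, and $\theta_i$ to the word containing $i$. The antibracket is the one generated by $\Delta''_o$. This is the usual cut-and-join algebra; compare \cite{Bar,CFL} and \cite[Section 6]{HVZ}.

\begin{prop}\label{spin}
The local system $\epsilon$ is isomorphic to the line spanned by the product of one $\theta$ for each boundary circle and one $\pi_i$ for each boundary puncture. The isomorphism respects disjoint unions, and it turns the coefficient maps in $\Delta_o$ and $\delco$ into \eqref{signs}.
\end{prop}

\begin{proof}
We start with the standard construction \cite[Section 8.1]{FOOO}, \cite{CZ}. The spin structure gives a stable trivialization of $u^*TL$ on the boundary, unique up to homotopy. Pinch off spheres carrying the relative Chern number and use their complex orientations. This identifies $\epsilon_u$ with the corresponding line for the constant map to $(\C^N,\R^N)$. The identification is locally constant, because the trivialization extends to nearby fibers. It respects \eqref{tangent}, because the trivialization preserves the orientation of $TL$ at each node.

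For the constant map, pinch a loop parallel to each boundary circle. The closed part, the interior punctures and the X-nodes have complex orientations. Each disk that splits off contributes its constant sections minus its rotation, that is, $\R^N-\R$. Each boundary puncture contributes $\R-\R^N$. This gives the symbols, compatibly with disjoint union and with attaching at X-nodes.

By the same pinching, each rule in \eqref{signs} can be checked on a piece split off at X-nodes. The other boundary punctures are direct summands of $t_u$ and play no part. The three pieces are a disk with two boundary punctures, two disks with one boundary puncture each, and a sphere with one interior puncture. Each component also has one interior point for its node. So the three rules hold up to three signs that depend only on $N$.

Now multiply the isomorphism on each connected component by $\sigma_1^b\sigma_2^{g-1}\sigma_3^n$, where $\sigma_i=\pm1$. This changes the three signs by $\sigma_1$, $\sigma_1\sigma_2$ and $\sigma_1\sigma_3$. They can therefore all be made positive.
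\end{proof}

For a connected type, let $A^\Omega_\tau$ be the corresponding component of $A$ with $H^*(Y_\tau)$ replaced by $\Omega^*(Y_\tau)$. For a disconnected type we also keep the partition into components. Define $V\to A^\Omega$ by discarding simplices of positive dimension, forgetting the families, and integrating over the auxiliary variables. This kills the $R_i$ and $\Delta_c$, and turns $\int_L$ into ordinary integration. By Proposition~\ref{spin} it is a morphism of dg BV algebras.

\begin{thm}\label{potential}
Fix Riemannian metrics on $X$ and $L$. The solution of Theorem~\ref{main} gives a potential $\Phi=\sum_\tau\hbar^gT^\beta\Phi_\tau$, summed over connected types, with $\Phi_\tau\in A$ and
\[
\Delta_o'\Phi+\hbar\Delta_o''\Phi+\delco\Phi+\tfrac12\{\Phi,\Phi\}=0.
\]
Up to homotopy of solutions it depends only on $(X,\omega,L)$, the spin structure and the metrics.
\end{thm}

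Here a homotopy is a solution with coefficients in the de Rham algebra of $[0,1]$.

\begin{proof}
We use the standard transfer by a propagator. Write $S$ also for the image of the solution in $A^\Omega$. Let $\mathcal H$ be harmonic projection for the product metrics, and let $\eta$ be the Hodge homotopy, so that $1-\mathcal H=d\eta+\eta d$.

The operator $\Delta$ on $A^\Omega$ is built from two closed currents: integration over the diagonal of $L\times L$, and integration over $L\subset X$. Let $\Delta_0$ be the operator obtained by composing these currents with $\mathcal H$. Let $G$ be the even operator obtained by composing them with $\eta$. The new currents on $L\times L$ are symmetric, since the flip is an isometry. Pairing a smooth form with a current in some of its variables gives a smooth form, so both operators are defined.

With suitable signs on the two terms of $G$ we have $[d,G]=\Delta-\Delta_0$. The operators $\Delta$, $\Delta_0$ and $G$ commute in the graded sense, as in Theorem~\ref{bv}, because their terms act on disjoint sets of punctures. Hence
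\[
(d+\Delta_0)\,e^Ge^S=e^G(d+\Delta)e^S=0.
\]
The exponentials converge by \eqref{order}.

Since $G$ has order at most two, $e^{tG}e^S=e^{S_t}$, where $S_0=S$ and
\[
\dot S_t=GS_t+\tfrac12\bigl(G(S_t^2)-2S_tGS_t\bigr).
\]
The right-hand side preserves connected types. The projection $\mathcal H$ is multiplicative, kills $d$, and turns $\Delta_0$ into the operators on cohomology. So $\Phi=\mathcal HS_1$ solves the QME. Only $\Delta''_o$, acting within a connected surface, raises the genus. This accounts for the factor $\hbar$.

The transfer applies unchanged to forms on $Y_\tau\times[0,1]$. It therefore turns gauge equivalences, and the parametrized solutions in the proof of Theorem~\ref{main}, into homotopies. In those parametrized solutions we may also vary the embeddings and Thom forms of Section~\ref{chains}. Any two choices of these are joined by a path after adding Euclidean factors.
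\end{proof}

\section{Algebraic Structures}\label{structures}

\begin{prop}
Let $L$ be spin. The terms of $\Phi$ with $g=n=0$, $b=1$ and $m\ge1$ define a curved cyclic $A_\infty$ structure on $H^*(L)$ over the Novikov ring. If $[L]=0$ in $H_N(X;\R)$, this structure has a quantization: the terms with $n=0$ extend it to a solution of
\[
\Delta_o'\Phi+\hbar\Delta_o''\Phi+\tfrac12\{\Phi,\Phi\}=0.
\]
\end{prop}

\begin{proof}
None of the three BV operators produces a single nonempty word in genus zero. So the disk terms satisfy $\{\Phi,\Phi\}=0$ modulo the empty word, which is the curved cyclic $A_\infty$ relation. If $[L]=0$, then $\delco=0$ on $A$. The remaining operations commute with setting the closed variables to zero.
\end{proof}

Ulmer \cite[Theorem C]{Ulm} proves a categorical analogue of the second assertion, assuming the existence of an open-closed solution.

\begin{rem}
In \cite[Conjecture 7.2]{HVZ}, the expectation that the Gromov--Witten potential solves the QME is summarized as the existence of a symmetric open-closed TCFT. That is a morphism from the BV algebra of the point to an algebraic one, preserving numbers of punctures. We have proved the expectation, but we have not constructed such a morphism.

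In general the potential is not the image of the solution for the point under any such morphism. Let $L$ be a small circle in a two-torus, and let $\tau$ be the type of the small disk with one boundary puncture. Then $M_\tau=L$, the empty frame is regular, and $\tau$ cannot be obtained by attaching. Hence $\Phi_\tau=\pm1\in H^0(L)$. The solution for the point has no term for a disk with one puncture. Such disks are also the source of the curvature in \cite{HH2}.
\end{rem}

\end{document}
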